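\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{question}[theo]{Question}
\newtheorem{fact}[theo]{Fact}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\borg}{\partial\Gamma}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}

\title{The Combinatorial Loewner Property on Boundaries of Thick Right-Angled Buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

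\begin{document}
\maketitle

\begin{abstract}
We give a criterion for the boundary of a thick right-angled hyperbolic building to satisfy the combinatorial Loewner property. It applies in every dimension and for every thickness. It contains the theorem of A. Clais on the buildings of the dodecahedron and of the 120-cell. It also yields infinitely many new types of buildings of dimension 3, examples of non-constant thickness, and examples whose boundaries have arbitrarily large dimension. We then show that some of the boundaries obtained in this way do not attain their conformal dimension. This disproves, for boundaries of hyperbolic groups, the conjecture of B. Kleiner that the combinatorial Loewner property implies the Loewner property.
\end{abstract}

\section{Introduction}

\subsection{Starting point}

Many rigidity theorems in negative curvature are proved on the boundary at infinity, where quasi-isometries become quasi-Moebius homeomorphisms. The method works best when the boundary is a Loewner space in the sense of J. Heinonen and P. Koskela \cite{HK}. M. Bourdon and H. Pajot showed that this holds for right-angled Fuchsian buildings and deduced their quasi-isometric rigidity (see \cite{BP}). Apart from Fuchsian buildings and rank one symmetric spaces, essentially no example is known.

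The \emph{combinatorial Loewner property} (CLP) is a discrete substitute, introduced by B. Kleiner in \cite{Kl} and developed by M. Bourdon and B. Kleiner in \cite{BK}. It is invariant under quasi-Moebius maps, it follows from the Loewner property, and it holds for several families of Coxeter groups. Much of its interest comes from the following conjecture.

\begin{conj}[{\cite[Conjecture 7.5]{Kl}}]\label{conj}
If the boundary of a hyperbolic group satisfies the CLP, then it is quasi-Moebius homeomorphic to a Loewner space.
\end{conj}

The conjecture was also stated for approximately self-similar spaces. R. Anttila and S. Eriksson-Bique disproved that version in \cite{AE} (see also \cite{AER}). Their examples are fractals built by graph substitution, and they leave open the case of groups.

For thick buildings of dimension larger than 2, the reference result is due to A. Clais.

\begin{theo}[\cite{Cl1}]\label{clais}
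The CLP holds on the boundary of the right-angled buildings of constant thickness $q\geq3$ whose chamber is the right-angled dodecahedron of $\mathbb H^3$ or the right-angled 120-cell of $\mathbb H^4$.
\end{theo}

His proof uses the constant thickness to replace the building by an apartment. It then needs the symmetry group of the chamber to have a simplex as fundamental domain. This leaves two questions.

\begin{question}
Which other right-angled hyperbolic buildings have a boundary satisfying the CLP? Are these boundaries Loewner spaces?
\end{question}

\subsection{Main results}

Let $\G$ be a finite simplicial graph with vertex set $S$, and let $q_s\geq 3$ be an integer for each $s\in S$. The graph product
\[\Gamma=\langle s\in S\mid s^{q_s}=e,\ st=ts\text{ if $s$ and $t$ are adjacent}\rangle\]
acts simply transitively on the chambers of the right-angled building of thickness $(q_s)$. Write $\Gamma_I$ for the subgroup generated by $I\subset S$.

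A subset $I$ is \emph{spherical} if its vertices are pairwise adjacent; the empty set is spherical. It is \emph{inseparable} if it is not spherical and $I\setminus J$ spans a connected graph for every spherical $J\subset I$. The group $\Gamma$ is hyperbolic if and only if $\G$ has no induced 4-cycle \cite{Me}. In that case $\partial\Gamma_I$ is non-empty and connected if and only if $I$ is inseparable \cite{DM}. Unless otherwise stated, \emph{we assume that $\Gamma$ is hyperbolic and that $S$ is inseparable}. A \emph{symmetry} is an automorphism of $\G$ that preserves $(q_s)$.

\begin{defi}\label{obstruction}
A proper subset $I\subsetneq S$ is an \emph{obstruction} if it has all four of the following properties.
\begin{enumerate}[(a)]
\item $I$ is \emph{closed}: it contains every common neighbor of two distinct non-adjacent vertices of $I$.
\item $I$ is inseparable.
\item For every symmetry $\sigma$, either $\sigma I=I$ or $I\cap\sigma I$ is spherical.
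\item $\Cdim(\partial\Gamma_I)=\Cdim(\borg)$.
\end{enumerate}
\end{defi}

\begin{theo}\label{main}
If there is no obstruction, then $\borg$ satisfies the CLP.
\end{theo}

The first three conditions can be read on the graph, and they often leave no candidate. The last one shows that the CLP holds whenever all proper parabolic limit sets have smaller conformal dimension than $\borg$. The closest earlier statement is \cite[Theorem 1.1]{BK}. It concerns Coxeter groups, and it requires in addition that distinct proper connected parabolic limit sets have totally disconnected or empty intersection.

For $n\geq5$, the \emph{Löbell polyhedron} $L_n$ is the compact right-angled polyhedron of $\mathbb H^3$ with two $n$-gonal faces separated by a belt of $2n$ pentagons (see \cite{Ve}). The dodecahedron is $L_5$.

\begin{coro}\label{polytopes}
Let $\G$ be the adjacency graph of the facets of a compact right-angled hyperbolic polytope $P$. Then $\borg$ satisfies the CLP in each of the following cases.
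\begin{enumerate}
\item $P$ is the dodecahedron or the 120-cell, and the thickness is constant.
\item $P$ is the dodecahedron, and the twelve thicknesses are arbitrary in $\{3,4,5\}$.
\item $P=L_n$ with $n\geq6$, the pentagons have a common thickness $q\geq3$, and the two $n$-gons have arbitrary thicknesses at least $q$.
\end{enumerate}
\end{coro}

The first case is Theorem \ref{clais}. The next result removes the restriction on the dimension and shows that Conjecture \ref{conj} is false.

\begin{theo}\label{counter}
The following hyperbolic groups have a boundary that satisfies the CLP and is not quasi-Moebius homeomorphic to a Loewner space.
\begin{enumerate}
\item For every $q\geq3$, the graph product of copies of $\Z/q\Z$ over the graph with ten vertices obtained by subdividing each edge of the complete graph $K_4$.
\item For every hyperbolic graph product $\Gamma_0$ of finite cyclic groups of orders at least $3$, a graph product containing $\Gamma_0$ as a parabolic subgroup. If $\Gamma_0$ has constant thickness $q$, so does this group.
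\end{enumerate}
In particular, for every $q\geq3$ there are such buildings of constant thickness $q$ whose boundaries have arbitrarily large topological dimension.
\end{theo}

We do not prove a converse to Theorem \ref{main}. Nor do we decide whether the boundaries in Corollary \ref{polytopes} are Loewner spaces.

\subsection{Organization of the article}

Section \ref{sec mod} recalls the combinatorial modulus. Section \ref{sec steps} outlines the proofs and indicates the origin of the ideas they use. Section \ref{sec build} describes the building and its folding maps. In Section \ref{sec walls} we study the curves that meet a given set of building-walls. Theorem \ref{main} is proved in Section \ref{sec para}. Section \ref{sec attain} gives a condition under which the conformal dimension is not attained. Section \ref{sec ex} contains the examples.

\subsection{Terminology and notation}

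We identify a curve with its image, so a connected finite union of curves is a curve. The \emph{star} $\st(s)$ consists of the vertex $s$ and its neighbors. The largest cardinality of a spherical set is $\omega$. In an inseparable set every vertex has two non-adjacent neighbors. By a theorem of G. Dirac \cite{Di}, such a set contains an induced cycle of length at least $4$, hence at least $5$ under our assumptions. The letters $C$ and $c$, when they denote numbers, are positive constants that may change from line to line. They never depend on the scales or on the functions $\rho$ under consideration.

\section{Combinatorial modulus and the CLP}\label{sec mod}

In this section $(Z,d)$ is the boundary of a one-ended hyperbolic group, equipped with a visual metric. It is connected and locally connected \cite{BM,Sw}, so it is itself a curve by the Hahn--Mazurkiewicz theorem.

\subsection{Definitions}

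Let $G$ be a finite covering of $Z$ and $\rho:G\to[0,+\infty)$. For $\gamma\subset Z$ set $L_\rho(\gamma)=\sum_{v\cap\gamma\neq\emptyset}\rho(v)$. The function $\rho$ is \emph{admissible} for a family of curves $\F$ if $L_\rho\geq1$ on $\F$. The \emph{combinatorial $p$-modulus} of $\F$ is
\[\Mod_p(\F,G)=\min\Big\{\sum_{v\in G}\rho(v)^p:\rho\text{ admissible for }\F\Big\}.\]
It is monotone and finitely subadditive in $\F$. A minimizer vanishes on the members of $G$ that meet no curve of $\F$. If each member of $G$ meets at most $N$ members of $G'$ and conversely, the moduli for $G$ and $G'$ agree up to a factor depending only on $N$ and $p$ (see the proof of \cite[Proposition 2.2]{BK}).

Fix $0<\lambda<1$. An \emph{approximation} is a sequence of finite coverings $G_k$ whose members have diameter at most $C\lambda^k$, and such that every ball of radius $\lambda^k$ meets at most $C$ members of $G_k$. By the previous remark, the next definition depends neither on the approximation nor on $\lambda$.

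\begin{defi}[\cite{BK}]
Let $p>1$. The space $Z$ satisfies the \emph{CLP with exponent $p$} if there are positive increasing functions $\phi,\psi$ on $(0,+\infty)$, with $\lim_{t\to0}\psi(t)=0$, with the following property. For all disjoint non-degenerate continua $X_1,X_2$ and all $k$ with $\lambda^k\leq\min_i\diam X_i$, the family $\F(X_1,X_2)$ of curves joining them satisfies
\[\phi(1/\Delta)\leq\Mod_p(\F(X_1,X_2),G_k)\leq\psi(1/\Delta),\qquad\text{where }\Delta=\frac{\dist(X_1,X_2)}{\min_i\diam X_i}.\]
\end{defi}

\subsection{Conformal dimension}

The \emph{conformal dimension} $\Cdim$ of a compact uniformly perfect doubling space is the infimum of the numbers $Q'$ for which it carries an Ahlfors $Q'$-regular metric $d'$ quasisymmetric to the given one. It does not increase on passing to a closed uniformly perfect subset (see \cite[Chapter 14]{He}). Given such a $d'$, let $\mu'$ be its Hausdorff measure and $\diam'$ its diameter. Then $\mu'$ is doubling for the original metric. Moreover, there is $\alpha>0$ such that every ball $B$ of radius $R$ for the original metric satisfies
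\begin{equation}\label{AR}
(\diam'B)^{Q'}\leq C\mu'(B)\qquad\text{and}\qquad\diam'B\leq CR^\alpha
\end{equation}
(see \cite[Chapters 10 and 11]{He}). Between bounded spaces, quasi-Moebius and quasisymmetric maps coincide. We use two further results. The first combines the theorem of S. Keith, B. Kleiner and M. Carrasco, which identifies $\Cdim(Z)$ with a critical exponent, and the submultiplicativity of the modulus.

\begin{theo}[{\cite[Corollary 1.4]{Car}, \cite[Section 3]{BK}}]\label{critical}
Assume that $Q=\Cdim(Z)>1$. For $\delta>0$ small enough, the $Q$-modulus of the family of curves of diameter at least $\delta$, computed in $G_k$, is bounded below independently of $k$.
\end{theo}

\begin{theo}[{J. Tyson, see \cite[Corollary 4.2.2]{MT}}]\label{tyson}
An Ahlfors $Q$-regular $Q$-Loewner space has conformal dimension $Q$.
\end{theo}

Hence a space that does not attain its conformal dimension is not quasi-Moebius homeomorphic to a Loewner space.

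\section{Steps in the proofs}\label{sec steps}

All moduli are computed with the exponent $Q=\Cdim(\borg)$. For a non-spherical set $I$, let $m_k(I)$ be the modulus on scale $k$ of the curves that meet the boundaries of all the building-walls of type in $I$ along the base chamber. The CLP follows once $m_k(S)$ is comparable to the largest of these numbers.

\paragraph{Following galleries.}
Following a curve by means of reflections or rotations is the method of \cite{BK} and \cite{Cl1}. We use it on all scales at once. Folding maps, similar to those of M. Barlow and R. Bass on carpets \cite{BB}, place a copy of a single curve in the shadow of each chamber of a gallery, in such a way that consecutive copies meet.

\paragraph{Gluing along Cantor sets.}
This is the new ingredient, and it is where thickness is used. Two non-adjacent vertices generate a group whose limit set is a Cantor set. A curve meeting the two corresponding walls can be led to a point of this set at bounded cost. Two such curves can be led to the same point, and so glued together. It follows that a maximal set $I$ for which $m_k(I)$ has the largest order of magnitude satisfies conditions (a) and (c).

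\paragraph{Curves near a parabolic limit set.}
If this set $I$ is proper, most of its modulus is carried by curves close to $\partial\Gamma_I$. Cutting these curves according to their distance to $\partial\Gamma_I$, as in \cite{BK}, gives conditions (b) and (d).

\paragraph{Parts of the boundary that carry no mass.}
The counterexamples of \cite{AE} contain a \emph{removable edge}, on which the extremal function vanishes by symmetry. We produce the same phenomenon in a building, at every location and scale, by means of automorphisms that do not preserve types.

\section{Locally finite right-angled hyperbolic buildings}\label{sec build}

The first two subsections gather standard facts, for which we refer to \cite{Gr}, \cite{Cap} and \cite[Sections 5 and 7]{Cl1}. The third introduces the folding maps.

\subsection{Chambers and building-walls}

A \emph{syllable of type $s$} is a non-trivial power of $s$. A word in syllables is \emph{reduced} if no sequence of commutations brings together two syllables of the same type. The reduced words representing $g\in\Gamma$ are the shortest ones, and they differ by commutations. Their length $|g|$ is the \emph{level} of $g$. The types that can come first in such a word form a spherical set. So do the types that can come last; we denote this second set by $T(g)$. The types of a reduced word of length $\omega+1$ form a non-spherical set.

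We view the building as the graph $\Sigma$ whose vertices, the \emph{chambers}, are the elements of $\Gamma$, with an edge of type $s$ between $g$ and $gs^a$ whenever $s^a\neq e$. Its metric is $d_c(g,h)=|g^{-1}h|$, and its edge paths are the \emph{galleries}. The subgroups $\Gamma_I$ are convex, and $\partial\Gamma_I\cap\partial\Gamma_J=\partial\Gamma_{I\cap J}$.

Let $D_s$ be the set of chambers that have no reduced word beginning with type $s$, and let $D_I=\bigcap_{s\in I}D_s$. Then
\begin{equation}\label{decomp}
\Gamma=\bigsqcup_{h\in\Gamma_I}hD_I,\qquad|hx|=|h|+|x|\quad\text{for }h\in\Gamma_I,\ x\in D_I.
\end{equation}
The \emph{building-wall} $gM_s$, or \emph{wall} for short, is the partition of $\Gamma$ into the \emph{dials} $gs^aD_s$. The dial $gs^aD_s$ consists of the chambers whose nearest point in $g\langle s\rangle$ is $gs^a$. The \emph{carrier} of the wall is $g\Gamma_{\st(s)}$. The edges between distinct dials are the edges of type $s$ in the carrier, and we say that they \emph{cross} the wall. Every edge crosses exactly one wall, and a geodesic crosses no wall twice. We write $\partial M$ for the limit set of the carrier of a wall $M$, and $\partial D$ for the limit set of a set of chambers $D$.

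\begin{fact}\label{walls}
\begin{enumerate}[i)]
\item The limit sets of the dials of $M$ are closed, they cover $\borg$, and any two of them intersect in $\partial M$. Thus a connected set that meets two of them meets $\partial M$.
\item The element $s$ fixes $\partial M_s$ pointwise.
\item The sets $\partial M_s$ are non-empty, and $\partial M_s\cap\partial M_t=\emptyset$ if $s,t$ are distinct and non-adjacent.
\end{enumerate}
\end{fact}

The last point holds because $\st(s)$ is not spherical, whereas $\st(s)\cap\st(t)$ is.

If we pass to a subset of $S$ or decrease the thicknesses, the new building embeds isometrically in the old one, so the conformal dimension does not increase. When $\G$ is a cycle of length $n\geq5$ and the thickness is a constant $q$, M. Bourdon \cite{Bou} proved that the conformal dimension is
\begin{equation}\label{bourdon}
\beta(n,q)=1+\frac{\log(q-1)}{\operatorname{arccosh}\frac{n-2}{2}}.
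\end{equation}
Since $\G$ contains an induced cycle of length at least $5$, we have $Q:=\Cdim(\borg)>1$.

\subsection{Shadows}

We fix a visual metric $d$ on $\borg$ of diameter at most $1$, comparable to $\lambda^{(\cdot|\cdot)}$, where $(\cdot|\cdot)$ is the Gromov product of $\Sigma$ at $e$. The \emph{cone} of a chamber $g$ is
\[C_g=\{h:|h|=|g|+d_c(g,h)\}=gD_{T(g)},\]
and its \emph{shadow} is $v_g=\partial C_g$. If a wall separates $e$ from $g$, then $C_g$ lies in the dial containing $g$. The shadow $v_g$ is the set of endpoints of the geodesic rays from $e$ through $g$. Hyperbolicity gives the following.

\begin{fact}\label{shadows}
\begin{enumerate}[i)]
\item $\diam v_g\leq C\lambda^{|g|}$. If $|g|=|h|$ and $\dist(v_g,v_h)\leq A\lambda^{|g|}$, then $d_c(g,h)\leq C(A)$. Conversely, if $d_c(g,h)\leq A$, then $\dist(v_g,v_h)\leq C(A)\lambda^{|g|}$.
\item On the $A\lambda^{|g|}$-neighborhood of $v_g$, the map $g^{-1}$ multiplies distances by $\lambda^{-|g|}$, up to a factor $C(A)$.
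\end{enumerate}
\end{fact}

From now on we use the approximation $G_k=(v_g)_{|g|=k}$. A function on $G_k$ is a function of the chambers of level $k$.

\subsection{Folding maps}

Let $f_s:\borg\to\partial D_s$ be the map equal to $s^{-a}$ on $s^a\partial D_s$. It is well defined and continuous by Fact \ref{walls}. If $T$ is spherical, the composition $f_T$ of the $f_s$ for $s\in T$, taken in any order, equals $h^{-1}$ on $h\partial D_T$ for each $h\in\Gamma_T$. Indeed, each element of $T$ preserves the dials of the walls $M_s$ of the other elements. For a chamber $g$ we set
\[\phi_g=g\circ f_{T(g)}.\]

\begin{lem}\label{fold}
\begin{enumerate}[i)]
\item The map $\phi_g$ is continuous with image $v_g$, and $\phi_e$ is the identity. In particular every shadow is a curve.
\item There is a covering of $\borg$ by at most $C$ sets on each of which $\phi_g$ multiplies distances by $\lambda^{|g|}$, up to a factor $C$.
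\item If $g$ and $g'$ are joined by an edge of type $s$, then $\phi_g=\phi_{g'}$ on $\partial M_s$.
\end{enumerate}
\end{lem}

\begin{proof}
On $h\partial D_{T(g)}$, with $h$ in the finite group $\Gamma_{T(g)}$, the map $\phi_g$ equals $gh^{-1}$. This gives i), and ii) follows from Fact \ref{shadows}.

For iii), we may assume that $g$ is the shortest element of $g\langle s\rangle$ and that $g'=gs^a$. Then $s\notin T(g)$ and $T(g')=T'\cup\{s\}$, where $T'$ is the set of neighbors of $s$ in $T(g)$. Let $\xi\in\partial M_s$. As $\Gamma_{T'}$ preserves $\partial M_s$, the point $\xi'=f_{T'}(\xi)$ lies in $\partial M_s$. So it is fixed by $s$ and by $f_s$. It is also fixed by $f_t$ for $t\in T(g)\setminus T'$, because $\Gamma_{\st(s)}\subset D_t$. Hence $\phi_g(\xi)=g\xi'=g'\xi'=\phi_{g'}(\xi)$.
\end{proof}

\section{Modulus of curves meeting building-walls}\label{sec walls}

Until the end of Section \ref{sec attain}, the exponent is $Q$. For a function $\rho$ on $G_k$ and $X\subset\borg$ we write
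\[\|\rho\|_X=\Big(\sum_{v_g\cap X\neq\emptyset}\rho(g)^Q\Big)^{1/Q},\qquad\|\rho\|=\|\rho\|_{\borg}.\]
By Fact \ref{shadows},
\begin{equation}\label{overlap}
\sum_{|g|=i}\|\rho\|_{v_g}^Q\leq C\|\rho\|^Q\qquad\text{for }i\leq k.
\end{equation}
Changing $k$ by $1$ changes every modulus by a bounded factor.

\begin{defi}
For a non-spherical set $I\subset S$, let $\F_I$ be the family of curves that meet $\partial M_s$ for every $s\in I$. We set
\[m_k(I)=\Mod_Q(\F_I,G_k),\qquad m_k^*=\max_Im_k(I).\]
\end{defi}

These numbers are positive, and $m_k(I)$ is non-increasing in $I$. A symmetry $\sigma$ induces an automorphism of $\Sigma$ that fixes $e$, so $m_k(\sigma I)=m_k(I)$. All curves in the families $\F_I$ have diameter at least
\[d_0=\min\{\dist(\partial M_s,\partial M_t):s,t\text{ distinct and non-adjacent}\}>0.\]

\subsection{First estimates}

The estimates of this subsection are adapted from \cite{BK}.

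\begin{lem}\label{pull}
Let $X\subset\borg$ and $\phi:X\to\borg$. Assume that $X$ is covered by at most $A$ sets on each of which $\phi$ multiplies distances by $\lambda^{k'-k}$, up to a factor $A$. For every $\rho$ on $G_{k'}$ there is a function $\phi^*\rho$ on $G_k$, supported on the shadows that meet $X$, such that
\[\|\phi^*\rho\|\leq C(A)\|\rho\|_{\phi(X)},\qquad L_{\phi^*\rho}(\gamma)\geq L_\rho(\phi(\gamma))\quad\text{for }\gamma\subset X.\]
\end{lem}

\begin{proof}
Say that $v\in G_k$ and $v'\in G_{k'}$ are related if $\phi(v\cap X)$ meets $v'$. Each shadow is related to at most $C(A)$ others. Define $\phi^*\rho(v)$ as the sum of $\rho(v')$ over the $v'$ related to $v$.
\end{proof}

\begin{lem}\label{gallery}
Let $(g_0,\dots,g_\ell)$ be a gallery, not necessarily geodesic, whose set of types $J$ is non-spherical. The family of curves that meet $\partial M$ for every wall $M$ crossed by this gallery has modulus at most $Cm_k(J)$ in $G_k$, where $C$ depends on the gallery.
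\end{lem}

\begin{proof}
Let $\gamma$ be such a curve and let $s$ be the type of the edge $(g_{i-1},g_i)$. There is $\xi\in\gamma\cap g_i\partial M_s$, and then $g_{i-1}^{-1}\xi=g_i^{-1}\xi\in\partial M_s$. So $\bigcup_ig_i^{-1}\gamma$ is a curve of $\F_J$. If $\rho$ is admissible for $\F_J$, then $\sum_i(g_i^{-1})^*\rho$ is admissible for our family.
\end{proof}

\begin{lem}\label{local}
Let $a,A>0$ and $0\leq j\leq k$. The curves of diameter at least $a\lambda^j$ contained in a given ball of radius $A\lambda^j$ form a family of modulus at most $C(a,A)\,m^*_{k-j}$ in $G_k$.
\end{lem}

\begin{proof}
By Fact \ref{shadows} ii) and Lemma \ref{pull}, it suffices to bound by $C(a)m_k^*$ the modulus of all curves of diameter at least $a$. Such a curve $\gamma$ contains two points joined by a geodesic line of $\Sigma$ that passes within $C(a)$ of $e$. By Fact \ref{walls}, $\gamma$ meets $\partial M$ for every wall $M$ crossed by this line. Take a segment of the line of length $\omega+1$, starting at a chamber nearest to $e$. Its set of types is non-spherical, and there are finitely many possible segments. We conclude with Lemma \ref{gallery}.
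\end{proof}

\begin{lem}\label{growth}
We have $\inf_km_k^*>0$. For every $\epsilon>0$ we have $m_k^*\leq C(\epsilon)e^{\epsilon k}$.
\end{lem}

\begin{proof}
The first assertion follows from Theorem \ref{critical} and Lemma \ref{local}. For the second, take an Ahlfors $Q'$-regular metric $d'$ quasisymmetric to $d$, with $Q'\geq Q$ close to $Q$, and set $\rho(g)=\diam'v_g$. Then $L_\rho(\gamma)\geq\diam'\gamma\geq c$ for the curves of diameter at least $d_0$. By \eqref{AR}, $\sum\rho(g)^{Q'}\leq C$. Hölder's inequality gives $m_k^*\leq C(\#G_k)^{1-Q/Q'}$, and $\#G_k$ grows at most exponentially.
\end{proof}

\begin{lem}\label{refine}
For every $\rho$ on $G_k$ and every $j\geq0$ there is $\rho'$ on $G_{k+j}$ such that $\|\rho'\|^Q\leq Cm_j^*\|\rho\|^Q$ and $L_{\rho'}(\gamma)\geq L_\rho(\gamma)$ for all curves $\gamma$ of diameter at least $d_0$.
\end{lem}

\begin{proof}
Let $|g|=k$. If such a curve meets $v_g$, it has a subcurve of diameter at least $d_0\lambda^k/3$ in the $\lambda^k$-neighborhood of $v_g$. Let $\rho_g$ be a minimal admissible function on $G_{k+j}$ for these subcurves. By Lemma \ref{local}, $\|\rho_g\|^Q\leq Cm_j^*$. The supports of the $\rho_g$ have bounded overlap, so $\rho'=\sum_g\rho(g)\rho_g$ is as required.
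\end{proof}

\subsection{Following a gallery}

\begin{prop}\label{follow}
Let $I$ be non-spherical, let $0\leq j\leq k$, and let $\rho$ be a function on $G_k$. Let $\mathcal E$ be a set of chambers with levels in $[j,k]$, connected by edges with types in $I$. Then there is a curve $E$ such that
\begin{enumerate}[i)]
\item $E$ meets $v_g$ for every $g\in\mathcal E$, and contains $v_g$ if moreover $|g|=k$,
\item $E\in\F_I$ if $e\in\mathcal E$,
\item $\displaystyle L_\rho(E)\leq C\,m_{k-j}(I)^{-1/Q}\sum_{g\in\mathcal E}(m^*_{|g|-j})^{1/Q}\|\rho\|_{v_g}$.
\end{enumerate}
The constant $C$ does not depend on $\mathcal E$.
\end{prop}

\begin{proof}
For $g\in\mathcal E$, Lemmas \ref{fold} and \ref{pull} give a function $\phi_g^*\rho$ on $G_{k-|g|}$. Lemma \ref{refine} turns it into a function $\rho_g$ on $G_{k-j}$ with
\[\|\rho_g\|\leq C(m^*_{|g|-j})^{1/Q}\|\rho\|_{v_g},\qquad L_{\rho_g}(\gamma)\geq L_\rho(\phi_g(\gamma))\quad\text{for }\gamma\in\F_I.\]
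Let $\bar\rho=\sum_{g\in\mathcal E}\rho_g$. By definition of the modulus, some $\gamma\in\F_I$ satisfies
\[L_{\bar\rho}(\gamma)\leq m_{k-j}(I)^{-1/Q}\|\bar\rho\|.\]
Let $E$ be the union of the curves $\phi_g(\gamma)$ for $g\in\mathcal E$, and of the shadows $v_g$ for $g\in\mathcal E$ of level $k$. Since $\gamma$ meets $\partial M_s$ for every $s\in I$, Lemma \ref{fold} iii) shows that $E$ is connected. So $E$ is a curve, and i) and ii) are clear.

The curves $\phi_g(\gamma)$ contribute at most $L_{\bar\rho}(\gamma)$ to $L_\rho(E)$. A shadow of level $k$ contributes at most $C\|\rho\|_{v_g}$. This is bounded by the corresponding term in iii), because $m_{k-j}(I)\leq m^*_{k-j}$.
\end{proof}

\subsection{Gluing along Cantor sets}

\begin{prop}\label{glue}
\begin{enumerate}[i)]
\item If $I\cap J$ is non-spherical, then $m_k(I\cup J)\geq c\min\{m_k(I),m_k(J)\}$.
\item If $r$ is adjacent to two distinct non-adjacent vertices of $I$, then $m_k(I\cup\{r\})\geq c\,m_k(I)$.
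\end{enumerate}
\end{prop}

\begin{proof}
Let $s,t$ be distinct non-adjacent vertices, taken in $I\cap J$ for i), and among the neighbors of $r$ in $I$ for ii). Let $\rho$ be a function on $G_k$. For $(a_1,\dots,a_k)\in\{1,2\}^k$, let $g_i$ be the product of the first $i$ syllables of
\[s^{a_1}t^{a_2}s^{a_3}t^{a_4}\cdots.\]
As $q_s,q_t\geq3$, the chamber $g_i$ has level $i$ and takes $2^i$ values, equally often. By \eqref{overlap}, the average of $\sum_{i=0}^k2^{i/2}\|\rho\|^Q_{v_{g_i}}$ over all sequences is at most $C\|\rho\|^Q$. So we can fix a sequence with
\[\|\rho\|^Q_{v_{g_i}}\leq C2^{-i/2}\|\rho\|^Q\qquad\text{for }0\leq i\leq k.\]
Lemma \ref{growth} then gives $\sum_i(m_i^*)^{1/Q}\|\rho\|_{v_{g_i}}\leq C\|\rho\|$.

Apply Proposition \ref{follow} with $j=0$ and $\mathcal E=\{g_0,\dots,g_k\}$. We obtain a curve $E_I\in\F_I$ that contains $v_{g_k}$ and satisfies $L_\rho(E_I)\leq Cm_k(I)^{-1/Q}\|\rho\|$. In case i) we obtain $E_J$ in the same way. Both curves contain $v_{g_k}$, so $E_I\cup E_J\in\F_{I\cup J}$. In case ii), the shadow $v_{g_k}$ meets $\partial\Gamma_{\{s,t\}}\subset\partial M_r$, so $E_I\in\F_{I\cup\{r\}}$. It remains to take for $\rho$ a minimal admissible function for $\F_{I\cup J}$ or for $\F_{I\cup\{r\}}$.
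\end{proof}

\subsection{How to prove the CLP}

The next two propositions follow the scheme of \cite{BK} and \cite{BoK}, with Proposition \ref{follow} as the only tool.

\begin{prop}\label{bounded}
The sequence $m_k(S)$ is bounded.
\end{prop}

\begin{proof}
Choose an integer $A$ such that two chambers of the same level whose shadows meet are at distance at most $A$. Let $l\geq2A$, and let $j\geq j_0$, where $j_0$ is so large that the shadows of level at least $j_0$ have diameter at most $d_0/4$. By Lemma \ref{local} there is a function $\rho$ on $G_{j+l}$, admissible for the curves of diameter at least $d_0/2$, with $\|\rho\|^Q\leq Cm^*_{j+l}$. Define $\tilde\rho$ on $G_{j+A}$ by
\[\tilde\rho(g)=\sum_{d_c(g,h)\leq A}\|\rho\|_{v_h}.\]
By \eqref{overlap}, $\|\tilde\rho\|\leq C\|\rho\|$.

Let $\eta$ be a curve of diameter at least $d_0$. Let $\mathcal E$ be the set of chambers within distance $A$ of a chamber of level $j+A$ whose shadow meets $\eta$. This set is connected, and its levels lie in $[j,j+2A]$. Proposition \ref{follow}, with $I=S$, gives a curve $E$ of diameter at least $d_0/2$ such that
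\[1\leq L_\rho(E)\leq Cm_l(S)^{-1/Q}L_{\tilde\rho}(\eta).\]
Thus $Cm_l(S)^{-1/Q}\tilde\rho$ is admissible for every $\F_I$. It follows that $m_j^*\,m_l(S)\leq C_0\,m^*_{j+l}$, with $C_0$ independent of $j$ and $l$. By iteration, $m^*_{j_0+nl}\geq(m_l(S)/C_0)^n\,m^*_{j_0}$ for all $n$. Lemma \ref{growth} forces $m_l(S)\leq C_0$.
\end{proof}

\begin{prop}\label{toCLP}
If $\sup_km_k^*<\infty$ and $\inf_km_k(S)>0$, then $\borg$ satisfies the CLP with exponent $Q$.
\end{prop}

\begin{proof}
Let $X_1,X_2$ be disjoint continua of relative distance $\Delta$, with $\lambda^k\leq\delta:=\diam X_1\leq\diam X_2$. Let $j\leq k$ be the least non-negative integer with $\lambda^j\leq\delta$.

\emph{Upper bound.} Fix $\xi\in X_1$. If $\Delta\geq t$, every curve from $X_1$ to $X_2$ has a subcurve of diameter at least $\min\{t,1\}\delta$ within distance $2\delta$ of $\xi$. By Lemma \ref{local} the modulus is at most $C(t)$.

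If $\Delta$ is large, there are $N\geq c\log\Delta$ annuli $\{R\leq d(\xi,\cdot)\leq2R\}$, with $R\geq\delta$, that separate $X_1$ from $X_2$ and such that no shadow of level $k$ meets two of them. By Lemma \ref{local}, each annulus gives an admissible function of bounded norm, supported on the shadows that meet it. Averaging these $N$ functions shows that the modulus is at most $CN^{1-Q}$. This tends to $0$ as $\Delta\to\infty$.

\emph{Lower bound.} Assume $\Delta\leq t$ and let $\rho$ be admissible for $\F(X_1,X_2)$. Choose subcontinua $X_i'\subset X_i$ of diameter at least $\delta/3$ whose union has diameter at most $(t+2)\delta$. Call a chamber $g$ with $j\leq|g|\leq k$ \emph{heavy} if
\[\|\rho\|_{v_g}^Q>A\lambda^{(|g|-j)/2}\|\rho\|^Q.\]
By \eqref{overlap} there are at most $CA^{-1}\lambda^{-(i-j)/2}$ heavy chambers of level $i$. So the diameters of all the heavy shadows add up to at most $CA^{-1}\lambda^j$. We fix $A$ so that this is less than $\delta/3$. As $X_i'$ is connected, it contains a point $\xi_i$ that lies in no heavy shadow.

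Take geodesic rays from $e$ to $\xi_1$ and to $\xi_2$. Their chambers of level $j$ are at distance at most $n=n(t)$, by Fact \ref{shadows}. We may assume from the start that $k\geq j+n$, since replacing $k$ by $k+n$ changes the modulus by a factor depending only on $t$. Let $\mathcal E$ consist of the chambers of levels $j$ to $k$ on the two rays, together with a geodesic joining the two chambers of level $j$. Its levels lie in $[\max\{j-n,0\},k]$. The chambers on the rays are not heavy, so $\sum_{g\in\mathcal E}\|\rho\|_{v_g}\leq C(t)\|\rho\|$. Proposition \ref{follow}, with $I=S$, gives a curve through $\xi_1$ and $\xi_2$ of $\rho$-length at most $C(t)\|\rho\|$. Therefore $\|\rho\|\geq1/C(t)$.
\end{proof}

\section{Curves near a parabolic limit set}\label{sec para}

In this section we bound $m_k(I)$ for a closed set $I$, and we deduce Theorem \ref{main}.

\subsection{Modulus of curves near a closed parabolic limit set}

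Let $I\subsetneq S$ be closed and non-spherical. We set
\[m_k'=\max\{m_k(\{s,t,r\}):s,t\in I\text{ distinct and non-adjacent},\ r\notin I\}.\]
Let $Y=\partial D_I$. For $g\in\Gamma_I$ we have $gD_I\subset C_g$, so $gY\subset v_g$. By \eqref{decomp}, for every $j\geq0$,
\begin{equation}\label{cover}
\borg=\bigcup_{g\in\Gamma_I,\ |g|<j}gY\ \cup\bigcup_{g\in\Gamma_I,\ |g|=j}v_g.
\end{equation}
For each $g\in\Gamma_I$ we pick a point $\xi_g\in v_g\cap\partial\Gamma_I$. It exists because finitely many translates of $D_{T(g)}\cap\Gamma_I$ cover the infinite group $\Gamma_I$. Every point of $Y$ lies in $r^a\partial D_r$ for some $r\notin I$ with $r^a\neq e$. Finally, we set
\[Y^+=\bigcup_{h\in\Gamma_I,\ |h|\leq\omega}hY,\qquad U=\bigcup_{h\in\Gamma_I,\ |h|=\omega+1}v_h.\]
These two closed sets cover $\borg$.

\begin{lem}\label{away}
\begin{enumerate}[i)]
\item For $g\in\Gamma_I$, the curves of $\F_I$ that meet $gY$ have modulus at most $C(g)m_k'$ in $G_k$.
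\item The curves joining $Y$ to $U$ have modulus at most $Cm_k'$ in $G_k$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Let $\gamma\in\F_I$ contain $g\xi$, with $\xi\in Y\cap r^a\partial D_r$ as above. Consider a geodesic gallery from $e$ to $gr^a$ through $g$, and a wall $M$ that it crosses. The point $g\xi$ lies in the limit set of a dial of $M$ that does not contain $e$.

We claim that $\gamma$ also meets the limit set of the dial containing $e$. If the type of $M$ belongs to $I$, let $s$ be this type. Otherwise the type is $r$, and we choose $s\in I$ not adjacent to $r$, which is possible since $I$ is closed and non-spherical. In both cases, either $M=M_s$ or no edge of $\Gamma_{\st(s)}$ crosses $M$. So $\partial M_s$ lies in the limit set of the dial containing $e$, which proves the claim.

Hence $\gamma$ meets $\partial M$. Precede the gallery by the galleries $(e,s,e)$ for all $s\in I$. The result has set of types $I\cup\{r\}$, and $\gamma$ meets the boundary of every wall that it crosses. Finitely many galleries arise in this way, so Lemma \ref{gallery} applies.

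ii) Let $\gamma$ join $Y\cap r^a\partial D_r$ to $v_h$, with $h\in\Gamma_I$ and $|h|=\omega+1$. The types of $h$ form a non-spherical subset of $I$. As $I$ is closed, one of them is not adjacent to $r$, and so $C_h\subset D_r$. Thus $\gamma$ meets $\partial M_r$.

By \eqref{decomp}, a wall $M$ that separates $e$ from $h$ has $D_I$ in the dial containing $e$. It has $C_h$ in another dial, so $\gamma$ meets $\partial M$. We apply Lemma \ref{gallery} to the gallery that goes from $r^a$ to $e$ and then geodesically to $h$.
\end{proof}

\begin{prop}\label{near}
\begin{enumerate}[i)]
\item If $\partial\Gamma_I$ is disconnected, then $m_k(I)\leq Cm_k'$.
\item If $\Cdim(\partial\Gamma_I)<Q$, there is $0<\theta<1$ such that for all $k$
\[m_k(I)^{1/Q}\leq C\Big(\theta^k+\sum_{j=0}^k\theta^j(m'_{k-j})^{1/Q}\Big).\]
\end{enumerate}
\end{prop}

\begin{proof}
i) Suppose that for every $j$ some curve of $\F_I$ avoids all the sets $gY$ with $g\in\Gamma_I$ and $|g|<j$. By \eqref{cover}, this curve lies within $C\lambda^j$ of $\partial\Gamma_I$. A Hausdorff limit of such curves is a continuum $E\subset\partial\Gamma_I$ that meets $\partial M_s$ for every $s\in I$. Then $gE$ meets $gs^aE$ for all $g\in\Gamma_I$ and $s\in I$, so $\bigcup_{g\in\Gamma_I}gE$ is connected. This set is dense in $\partial\Gamma_I$, since $\Gamma_I$ is non-elementary. This contradicts the assumption. So there is $j$ such that every curve of $\F_I$ meets some $gY$ with $|g|<j$, and Lemma \ref{away} i) applies.

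ii) In this proof $g$ ranges over $\Gamma_I$. Let $d'$ be an Ahlfors $Q'$-regular metric on $\partial\Gamma_I$, quasisymmetric to $d$, with $Q'<Q$. Fix $A$ such that $\diam v_g<A\lambda^{|g|}/2$ for all $g$, and set
\[\delta(g)=\diam'\big(\partial\Gamma_I\cap B(\xi_g,A\lambda^{|g|})\big).\]
If $v_g$ meets $v_{g'}$, then $d'(\xi_g,\xi_{g'})\leq\max\{\delta(g),\delta(g')\}$. The balls of a given level have bounded overlap, so \eqref{AR} gives $\theta<1$ such that
\begin{equation}\label{decay}
\sum_{|g|=j}\delta(g)^Q\leq C\max_{|g|=j}\delta(g)^{Q-Q'}\leq C\theta^{Qj}.
\end{equation}

By Fact \ref{shadows}, $gY^+$ lies within $C\lambda^{|g|}$ of $v_g$. Fix $j_0$ such that $gY^+$ and $v_g$ have diameter less than $d_0/4$ when $|g|\geq j_0$. We may assume $k\geq j_0$. By Lemma \ref{away} i), the curves of $\F_I$ that meet some $gY$ with $|g|<j_0$ have modulus at most $Cm_k'$. It remains to treat the other curves.

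Let $j_0\leq|g|<k$. A curve of $\F_I$ that meets $gY$ is not contained in $gY^+$. So it has a subcurve in $gY^+$ that joins $gY$ to $gU$. Apply Lemma \ref{away} ii) on scale $k-|g|$, and Lemma \ref{pull} to the map $g^{-1}$ on $gY^+$. We get a function $\rho_g$ on $G_k$, supported on the shadows that meet $gY^+$, with $\|\rho_g\|^Q\leq Cm'_{k-|g|}$ and $L_{\rho_g}\geq1$ on the curves of $\F_I$ that meet $gY$. For $|g|=k$, let $\rho_g$ be the indicator function of $g$. Set
\[\rho=\sum_{j_0\leq|g|\leq k}\delta(g)\rho_g.\]
For each level, the supports of the $\rho_g$ have bounded overlap. By \eqref{decay} and the triangle inequality,
\[\|\rho\|\leq C\theta^k+C\sum_{j=j_0}^{k-1}\theta^j(m'_{k-j})^{1/Q}.\]

Let $\gamma$ be one of the remaining curves. By \eqref{cover} it is covered by the closed sets $gY$ with $j_0\leq|g|<k$ and $v_g$ with $|g|=k$. Since $\gamma$ is connected, there is a chain of such sets, indexed by distinct chambers $g_1,\dots,g_n$, with the following properties. Each set meets $\gamma$, consecutive sets intersect, and the first and last contain points of $\gamma$ at distance at least $d_0$. Then $d(\xi_{g_1},\xi_{g_n})\geq d_0/2$, and
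\[L_\rho(\gamma)\geq\sum_i\delta(g_i)\geq\tfrac12\,d'(\xi_{g_1},\xi_{g_n})\geq c.\]
So $\rho/c$ is admissible for these curves.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{prop}\label{dominant}
Assume that there is no obstruction. Let $k_\nu\to\infty$ be a sequence such that, for some constant $A$, we have $m_j^*\leq Am^*_{k_\nu}$ whenever $j\leq k_\nu$. Then $m_{k_\nu}(S)/m^*_{k_\nu}$ does not tend to $0$.
\end{prop}

\begin{proof}
After extraction, $m_{k_\nu}(I)/m^*_{k_\nu}$ converges for every non-spherical $I$. Call $I$ \emph{dominant} if the limit is positive. Dominant sets exist, by definition of $m_k^*$. Let $I$ be a maximal one. We assume that $I\neq S$ and show that $I$ is an obstruction.

By Proposition \ref{glue} ii), $I$ is closed. By Proposition \ref{glue} i), it contains every dominant set $J$ such that $I\cap J$ is non-spherical. Taking $J=\sigma I$ gives condition (c). Taking $J=\{s,t,r\}$ shows that
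\[m'_{k_\nu}/m^*_{k_\nu}\longrightarrow0.\]
Since $I$ is dominant, Proposition \ref{near} i) shows that $\partial\Gamma_I$ is connected. This is condition (b).

Suppose that $\Cdim(\partial\Gamma_I)<Q$. Divide the inequality of Proposition \ref{near} ii), for $k=k_\nu$, by $(m^*_{k_\nu})^{1/Q}$. The first term tends to $0$, by Lemma \ref{growth}. The ratios $m'_{k_\nu-j}/m^*_{k_\nu}$ are at most $A$. They tend to $0$ for each fixed $j$, because $m'_{k-j}\leq C^jm_k'$. By dominated convergence $m_{k_\nu}(I)/m^*_{k_\nu}\to0$, a contradiction. So condition (d) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $m_k^*$ is unbounded. Then there is a sequence $k_\nu\to\infty$ with $m^*_{k_\nu}=\max_{j\leq k_\nu}m_j^*\to\infty$. By Proposition \ref{bounded}, $m_{k_\nu}(S)/m^*_{k_\nu}\to0$, which contradicts Proposition \ref{dominant}.

So $m_k^*$ is bounded, and it is bounded below by Lemma \ref{growth}. Proposition \ref{dominant} now applies to every sequence $k_\nu\to\infty$, and it gives $\inf_km_k(S)>0$. We conclude with Proposition \ref{toCLP}.
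\end{proof}

\section{Buildings whose boundary does not attain its conformal dimension}\label{sec attain}

This section is independent of Section \ref{sec para}. Its purpose is to prove the following theorem.

\begin{theo}\label{attain}
Assume that there are a symmetry $\sigma$ and vertices $r,b$ such that
\begin{enumerate}[i)]
\item $\sigma$ fixes every vertex of $\st(r)$,
\item $b$ has exactly two neighbors $s$ and $t$, and $\sigma$ exchanges them.
\end{enumerate}
Then no Ahlfors $Q$-regular metric on $\borg$ is quasisymmetric to $d$. In particular $\borg$ is not quasi-Moebius homeomorphic to a Loewner space.
\end{theo}

The vertices $s,t$ are non-adjacent, since $S$ is inseparable. They are moved by $\sigma$, so they do not belong to $\st(r)$. It follows that $\st(r)\cap\st(b)=\emptyset$.

\subsection{Removable open sets}

Let $H=b\,\partial D_b\setminus\partial M_b$. By Fact \ref{walls} this set is open, its frontier lies in $\partial M_b=\partial\Gamma_{\{s,t\}}$, and it contains the non-empty set $b\,\partial M_r$. We call \emph{holes} the sets $gH$ with $r\in T(g)$.

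\begin{lem}\label{holes}
Every ball of radius $R\leq1$ contains a ball of radius $cR$ that lies in a hole. No hole meets $\partial M_u$, for any $u\in S$.
\end{lem}

\begin{proof}
Let $r\in T(g)$. Then $T(g)\subset\st(r)$ is disjoint from $\st(b)$. Hence $bD_b\subset D_{T(g)}$ and $gH\subset v_g$. By Fact \ref{shadows} ii), $gH$ contains a ball of radius $c\lambda^{|g|}$. Now a ball of radius $R$ contains a shadow $v_h$ with $\lambda^{|h|}\geq cR$. We take $g=h$ if $r\in T(h)$, and $g=hr$ otherwise. As $v_g\subset v_h$, this proves the first assertion.

The reduced words of the chambers of the dial $gbD_b$ involve both $r$ and $b$. These two vertices lie in no common star. So $\Gamma_{\st(u)}$ is contained in the union of the other dials of $gM_b$, and $\partial M_u$ is disjoint from $gH$.
\end{proof}

Let $K$ be the group of automorphisms of the graph $\Sigma$ that fix $e$ and all its neighbors. We do not require them to preserve types. The group $K$ is compact, it acts continuously on $\borg$, and it permutes the shadows of each level. It preserves each dial of each wall $M_u$, hence also $\partial M_u$.

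\begin{lem}\label{orbit}
If $r\in T(g)$, then $g\,\partial M_b$ is contained in a single $K$-orbit.
\end{lem}

\begin{proof}
We use two kinds of automorphisms.

Let $w\in\Gamma_{\{s,t\}}$ and $u\in\{s,t\}\setminus T(w)$. As $s,t\notin T(g)$, the chamber $e$ lies in the dial $gwD_u$ of the wall $gwM_u$. Choose a permutation $a\mapsto a'$ of the non-zero exponents. The map that fixes this dial and sends $gwu^ax$ to $gwu^{a'}x$, for $x\in D_u$, is an automorphism of $\Sigma$ (compare \cite{Cap}). No edge at $e$ crosses the wall, because $gw$ involves $r\notin\st(u)$. So this automorphism belongs to $K$. Changing one exponent at a time, we see that $gw$ and $gw'$ are in the same $K$-orbit whenever $w,w'\in\Gamma_{\{s,t\}}$ have the same length and begin with the same type.

Next, extend $\sigma$ to an automorphism of $\Gamma$, hence of $\Sigma$. It preserves $D_r$ and fixes $\Gamma_{\st(r)}$ pointwise. Let $\tau$ be the map equal to $gx\mapsto g\sigma(x)$ on the dial $gD_r$, and to the identity elsewhere. Every edge that leaves this dial has both ends in the carrier $g\Gamma_{\st(r)}$, which $\tau$ fixes. So $\tau$ is an automorphism of $\Sigma$. Since $r\in T(g)$, we have $e\notin gD_r$, and therefore $\tau\in K$. This automorphism sends $gw$ to $g\sigma(w)$ for $w\in\Gamma_{\{s,t\}}$, so it exchanges the two possible first types.

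Thus, for each $n$, all the chambers $gw$ with $w\in\Gamma_{\{s,t\}}$ and $|w|=n$ are in one $K$-orbit. Let $\xi,\xi'\in g\,\partial\Gamma_{\{s,t\}}$. For each $n$, some element of $K$ sends $\xi$ into a shadow of level $|g|+n$ that contains $\xi'$. We conclude by compactness of $K$.
\end{proof}

\subsection{Proof of Theorem \ref{attain}}

Fix $k$, and choose distinct non-adjacent vertices $u,u'$ with $m_k(\{u,u'\})=m_k^*$. A \emph{chain} is a sequence $(h_1,\dots,h_n)$ of chambers of level $k$ such that consecutive shadows intersect, $v_{h_1}$ meets $\partial M_u$, and $v_{h_n}$ meets $\partial M_{u'}$. Let $\mathcal A_k$ be the set of functions $\rho:G_k\to[0,+\infty)$ such that $\sum_i\rho(h_i)\geq1$ for every chain.

This set is closed, convex and $K$-invariant. As $Q>1$, it has a unique element $\rho_k$ of least norm, and $\rho_k$ is $K$-invariant. The shadows that meet a curve of $\F_{\{u,u'\}}$ contain a chain without repetition. So by Lemma \ref{growth},
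\begin{equation}\label{below}
\|\rho_k\|^Q\geq m_k^*\geq c.
\end{equation}

\begin{lem}\label{vanish}
If $v_h$ is contained in a hole, then $\rho_k(h)=0$.
\end{lem}

\begin{proof}
Let $gH$ be a hole. Let $\rho$ be obtained from $\rho_k$ by setting it equal to $0$ on the shadows contained in $gH$. By minimality it suffices to show that $\rho\in\mathcal A_k$.

Consider a chain with some shadow contained in $gH$. Let $i$ and $j$ be the first and last indices for which this happens. By Lemma \ref{holes}, $1<i\leq j<n$. The shadows $v_{h_{i-1}}$ and $v_{h_{j+1}}$ are connected, they meet $gH$, and they are not contained in it. So both meet $g\,\partial M_b$. By Lemma \ref{orbit} there is $\kappa\in K$ such that $\kappa v_{h_{j+1}}$ meets $v_{h_{i-1}}$. Then
\[(h_1,\dots,h_{i-1},\kappa h_{j+1},\dots,\kappa h_n)\]
is a chain. Since $\rho_k$ is $K$-invariant,
\[\sum_l\rho(h_l)\geq\sum_{l<i}\rho_k(h_l)+\sum_{l>j}\rho_k(\kappa h_l)\geq1.\qedhere\]
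\end{proof}

\begin{proof}[Proof of Theorem \ref{attain}]
Assume that $d'$ is Ahlfors $Q$-regular and quasisymmetric to $d$, with measure $\mu'$. For a constant $C$ independent of $k$, the function $\rho'(h)=C\diam'v_h$ belongs to $\mathcal A_k$. The derivative of $\|\rho_k+\epsilon(\rho'-\rho_k)\|^Q$ at $\epsilon=0^+$ is non-negative. With Hölder's inequality this gives
\[\|\rho_k\|^Q\leq\sum_h\rho_k(h)^{Q-1}\rho'(h)\leq\|\rho_k\|^{Q-1}\Big(\sum_{\rho_k(h)>0}\rho'(h)^Q\Big)^{1/Q}.\]
Enclose each shadow $v_h$ of level $k$ in a ball $B_h$ of radius $C\lambda^k$. These balls have bounded overlap. Let $N_k$ be the union of those with $\rho_k(h)>0$. From \eqref{below} and \eqref{AR} we get
\[c\leq\|\rho_k\|^Q\leq C\mu'(N_k).\]

Holes are open. So by Lemma \ref{vanish}, a point of a hole belongs to $N_k$ for only finitely many $k$. By Lemma \ref{holes}, the complement of the union of the holes has no density point for the doubling measure $\mu'$, and so it has measure zero. Dominated convergence gives $\mu'(N_k)\to0$, a contradiction. The last assertion follows from Theorem \ref{tyson}.
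\end{proof}

\section{Right-angled buildings with boundary satisfying the CLP}\label{sec ex}

We now apply Theorems \ref{main} and \ref{attain}. We repeatedly use the following form of condition (c): \emph{a symmetry that preserves a pair of distinct non-adjacent vertices of an obstruction $I$ preserves $I$.}

\subsection{Buildings of dimension 3 and 4}

The graph of a compact right-angled hyperbolic polytope satisfies our standing assumptions, since its reflection group is hyperbolic and one-ended. For $L_n$, the vertices are the $x_i$ with $i\in\Z/2n\Z$, and two \emph{poles} $y_0,y_1$. The vertex $x_i$ is adjacent to $x_{i\pm1}$, to $x_{i\pm2}$, and to the pole with the parity of $i$.

\begin{lem}\label{lobell}
In the graph of $L_n$, $n\geq5$, every proper closed inseparable subset $I$ is a star.
\end{lem}

\begin{proof}
If a pole is not in $I$, then by closedness the $x_i\in I$ of its parity form a spherical set, so there are at most two of them. As $\#I\geq5$, the set $I$ contains a pole. If $I$ contains a pole and a vertex $x_i$ of the other parity, it contains their common neighbors $x_{i\pm1}$. So if $I$ contained both poles, it would be all of $S$. We may thus assume that $y_0\in I$ and $y_1\notin I$.

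If $I$ contains no odd $x_i$, then $I\subset\st(y_0)$. As $I$ contains an induced cycle of length at least $5$, we get $I=\st(y_0)$. If $I$ contains exactly one odd $x_i$, the neighbors of this vertex in $I$ form a spherical set, which is impossible.

So assume that the odd vertices of $I$ are $x_1$ and $x_3$. Then $I$ contains $\st(x_2)=\{y_0,x_0,\dots,x_4\}$. It does not contain $x_6$, because $x_5$ is a common neighbor of $x_3$ and $x_6$. Likewise $x_{-2}\notin I$. Any further even vertex of $I$ would be separated from $x_2$ by $y_0$. Hence $I=\st(x_2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polytopes}]
In each case we suppose that $I$ is an obstruction and reach a contradiction.

1. The graph $\G$ is the 1-skeleton of the icosahedron or of the 600-cell. Call this Euclidean polytope $P^*$. Its faces are simplices. Its isometry group $W$ is a finite reflection group that acts on $\G$ by symmetries, transitively on vertices. Let $\mathcal C\subset I$ be an induced cycle of length at least $5$, viewed as a closed polygon in $P^*$, and let $x,z$ be non-adjacent vertices of $\mathcal C$.

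Let $\sigma\in W$ be a reflection whose mirror $\Pi$ strictly separates $x$ from $z$. It preserves every vertex on $\Pi$ and every edge whose interior meets $\Pi$. If the common vertices of $\mathcal C$ and $\sigma\mathcal C$ formed a spherical set, then $\mathcal C\cap\Pi$ would be a convex subset of one edge. So $\mathcal C\setminus\Pi$ would be connected, which it is not. Condition (c) therefore gives $\sigma I=I$.

These reflections generate $W$. Indeed, choose fundamental cones $F\ni x$ and $wF\ni z$ separated by as few mirrors as possible; note that $z=wx$. None of these mirrors contains $x$ or $z$, since otherwise reflecting one of the two cones would lower their number. So they all strictly separate $x$ from $z$. The corresponding reflections generate the subgroup spanned by the simple reflections that occur in a reduced expression of $w$. If this subgroup were proper, it would preserve a proper face of $P^*$ containing $x$. That face would contain $z$, which is impossible since it is a simplex. Hence $I$ is $W$-invariant, and $I=S$.

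2. By Lemma \ref{lobell}, $I$ is a star. So $\partial\Gamma_I$ is the boundary of a building over a 5-cycle with thicknesses at most $5$. By \eqref{bourdon}, $\Cdim(\partial\Gamma_I)\leq\beta(5,5)<2.45$. On the other hand, by \cite[Theorem 1]{Cl2}, the dodecahedral building of constant thickness $q$ has conformal dimension at least $2+2\log(q-1)/\log(4+\sqrt{15})$. Taking $q=3$ gives $\Cdim(\borg)>2.67$. This contradicts (d).

3. Again $I$ is a star. The rotation $x_i\mapsto x_{i+2}$ is a symmetry. The stars of $x_i$ and $x_{i+2}$ are distinct, and both contain $x_{i+1}$ and the pole with the parity of $i$, which are non-adjacent. So (c) excludes $I=\st(x_i)$. If $I$ is the star of a pole, then $\Cdim(\partial\Gamma_I)=\beta(n,q)$. But the neighbors of $x_0$ form a 5-cycle with thicknesses at least $q$, so $\Cdim(\borg)\geq\beta(5,q)>\beta(n,q)$. This contradicts (d).
\end{proof}

\subsection{A counterexample to Conjecture \ref{conj}}

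\begin{proof}[Proof of Theorem \ref{counter}.1]
Call $1,2,3,4$ the vertices of $K_4$, and $b_{ij}$ the midpoints of its edges. The graph has no 4-cycle, and it remains connected after removing one vertex or two adjacent vertices. So the standing assumptions hold. Every permutation of $\{1,2,3,4\}$ is a symmetry.

An obstruction $I$ contains a cycle, hence three of the four original vertices, say $1,2,3$. The transposition $\sigma=(3\,4)$ fixes the non-adjacent vertices $1$ and $2$. So it preserves $I$, and $4\in I$. As $I$ is closed, it contains all the $b_{ij}$, and $I=S$. Thus there is no obstruction, and $\borg$ satisfies the CLP by Theorem \ref{main}. Theorem \ref{attain} applies with $\sigma=(3\,4)$, $r=b_{12}$ and $b=b_{34}$.
\end{proof}

\begin{rem}\label{twins}
Up to isomorphism, $\Sigma$ depends only on $\G$ and on the orders of the vertex groups \cite{HP}. So replacing a vertex group $\Z/q^N\Z$ by $(\Z/q\Z)^N$ does not change the boundary, up to a quasi-Moebius homeomorphism. The new group is the graph product obtained by replacing the vertex by $N$ pairwise adjacent copies of order $q$. In particular, the example above with thickness $4$ shows that Conjecture \ref{conj} fails for a right-angled Coxeter group with twenty generators.
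\end{rem}

\subsection{Buildings of arbitrary dimension}

Let $\Gamma_0$ be as in Theorem \ref{counter}.2. Its graph $\G_0$ is non-empty and has no induced 4-cycle, but we do not assume that it is inseparable. Choose a prime $\ell$ such that $(\ell-1)/2$ is more than twice the number of vertices of $\G_0$.

We first build a \emph{block} $\mathcal B$. Attach two new pendant vertices to each vertex of $\G_0$. Then add isolated vertices, until the total number of new vertices is $(\ell-1)/2$. We call the new vertices \emph{ports}, and we label them by the pairs $\pm y$ with $y\in\mathbb F_\ell\setminus\{0\}$. At least one port is isolated in $\mathcal B$.

The graph $\G$ consists of the elements of $\mathbb F_\ell$, called \emph{hubs}, and of one copy $\mathcal B_x$ of the block for each $x\in\mathbb F_\ell$. The port $\pm y$ of $\mathcal B_x$ is joined to the hubs $x+y$ and $x-y$. Thus a hub has at most one neighbor in each block. Two distinct hubs $a,a'$ have exactly one common neighbor, which lies in $\mathcal B_{(a+a')/2}$. The hubs and the ports span a subdivided complete graph on $\ell$ vertices.

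The copies of $\G_0$ keep their thicknesses, and all hubs and ports receive a thickness $q'$. For $x\in\mathbb F_\ell$, let $\sigma_x$ be the symmetry that sends the hub $a$ to $2x-a$ and carries each $\mathcal B_{x'}$ identically onto $\mathcal B_{2x-x'}$. It fixes $\mathcal B_x$ pointwise.

\begin{proof}[Proof of Theorem \ref{counter}.2]
We first check the standing assumptions. In a 4-cycle through a hub, the two neighbors of this hub lie in different blocks, so the fourth vertex is a hub. But two hubs have only one common neighbor. A 4-cycle without hubs lies in a copy of $\G_0$, so it is not induced. Next, a spherical set contains at most one hub and at most one port, and these are adjacent if both are present. After its removal, the remaining hubs and ports still span a connected graph, and every other remaining vertex is still adjacent to a port. So $S$ is inseparable.

Three hubs and their common neighbors form an induced 6-cycle, so $\Cdim(\borg)\geq\beta(6,q')$. We choose $q'$ so large that $\beta(6,q')$ exceeds the conformal dimension of every connected parabolic limit set of $\Gamma_0$. Suppose that $I$ is an obstruction. We distinguish cases according to its number of hubs.

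\emph{No hub.} Then $I$ lies in a block. Ports have at most one neighbor there, so $I$ lies in a copy of $\G_0$. This contradicts (d), by the choice of $q'$.

\emph{One hub $a$.} The connected set $I\setminus\{a\}$ lies in a block. So $a$ has at most one neighbor in $I$, which contradicts (b).

\emph{Two hubs $a,a'$.} The hub $a$ has at least two neighbors in $I$, so it has one in a block $\mathcal B_x$ with $x\neq(a+a')/2$. As $I\setminus\{a\}$ is connected, $I\cap\mathcal B_x$ also contains a neighbor of $a'$. These two ports are distinct, non-adjacent and fixed by $\sigma_x$. So $\sigma_x$ preserves $I$, and hence $\{a,a'\}$. This forces $x=(a+a')/2$, a contradiction.

\emph{At least three hubs $a,a',a''$.} The symmetries $\sigma_{(a+a')/2}$ and $\sigma_{(a+a'')/2}$ each exchange two hubs of $I$, so they preserve $I$. Their product is a non-trivial translation of $\mathbb F_\ell$. Hence $I$ contains all the hubs. As $I$ is closed, it contains all the ports, and then all the other vertices. So $I=S$, a contradiction.

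By Theorem \ref{main}, $\borg$ satisfies the CLP. Theorem \ref{attain} applies with $\sigma=\sigma_0$, with $r$ a vertex of the copy of $\G_0$ in $\mathcal B_0$, and with $b$ a port that is isolated in $\mathcal B_0$. If $\Gamma_0$ has constant thickness $q$, we take for $q'$ a power of $q$ and apply Remark \ref{twins} to the hubs and ports. This gives a building of constant thickness $q$.

Finally, T. Januszkiewicz and J. \'Swi\k{a}tkowski \cite{JS} constructed hyperbolic right-angled Coxeter groups $W_0$ of arbitrarily large virtual cohomological dimension. By \cite{BM}, their boundaries have arbitrarily large topological dimension. Take for $\G_0$ the graph of $W_0$. Then $\borg$ contains $\partial W_0$, as the boundary of an apartment of $\Gamma_0$. This proves the last assertion of Theorem \ref{counter}.
\end{proof}

\end{document}
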